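\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\err}{\mathcal{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\ub}{\overline{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Optimal homogenization estimates with a random drift]{Optimal error estimates and Gaussian fluctuations in stochastic homogenization for elliptic equations with a random drift}
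\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider linear uniformly elliptic equations in nondivergence form with a bounded random drift, in dimension $d\ge3$, under a finite range of dependence. We prove that if such an equation homogenizes, then the error in the Dirichlet problem is at most of order $\ep^{1/2}$ for $d=3$, $\ep|\log\ep|^{1/2}$ for $d=4$ and $\ep$ for $d\geq5$. No smallness, symmetry or invariant measure is assumed. These rates are optimal, and for $d=3,4$ we identify the Gaussian limit of the rescaled error. We also prove that, for an arbitrary diffusion matrix and any sufficiently weak drift, homogenization does hold once a suitable constant is subtracted from the drift.
\end{abstract}

\keywords{stochastic homogenization, random drift, error estimate, renormalization}
\subjclass[2020]{35B27, 35J15, 60K37}
\maketitle

\section{Introduction}

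\subsection{Motivation and informal summary of results}
We study the size and the law of the homogenization error for the problem
\begin{equation}\label{e.main}
\begin{cases}
-\tr\big(A(\tfrac x\ep)D^2u^\ep\big)-\frac1\ep\, b(\tfrac x\ep)\cdot Du^\ep=0&\text{in }U,\\
u^\ep=g&\text{on }\partial U.
\end{cases}
\end{equation}
The domain $U\subseteq\Rd$ is smooth and bounded, and $d\ge3$. The matrix $A$ is uniformly elliptic, the drift $b$ is bounded, and $(A,b)$ is a stationary random field with a finite range of dependence. This is the general linear equation without a zeroth-order term, and it describes the exit law of a diffusion in a random environment. It \emph{homogenizes} if $u^\ep$ converges uniformly to the solution $\ub$ of
\begin{equation}\label{e.hom}
-\tr(\Ab D^2\ub)=0\quad\text{in }U,\qquad \ub=g\quad\text{on }\partial U,
\end{equation}
for a deterministic matrix $\Ab$.

If $b=0$, homogenization always holds \cite{PV}, and much is known about its speed. Armstrong and Smart \cite{AS} proved an algebraic rate, and Armstrong and Lin \cite{AL} found the optimal scaling of the correctors. Green function estimates followed in \cite{AFL}, and sharp rates for the Dirichlet problem on the lattice in \cite{GT,GST}. This theory rests on the Alexandrov--Bakelman--Pucci and Krylov--Safonov estimates.

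With a drift, those estimates are no longer uniform in $\ep$, and homogenization can fail. Apart from drifts with a special structure, such as gradient or divergence-free fields, homogenization was established for small isotropic perturbations of the Laplacian. This is the work of Bricmont and Kupiainen \cite{BK} on the lattice and of Sznitman and Zeitouni \cite{SZ} in the continuum. In the latter setting Fehrman \cite{F} obtained a rate for \eqref{e.main} with an unspecified exponent. To our knowledge, the true size of the error was not known even in this perturbative regime.

We show that \emph{whenever} \eqref{e.main} homogenizes, however large the drift, the error is at most of order
\begin{equation}\label{e.err}
\err(\ep):=\begin{cases}\ep^{1/2}&\text{if }d=3,\\ \ep|\log\ep|^{1/2}&\text{if }d=4,\\ \ep&\text{if }d\ge5.\end{cases}
\end{equation}
In dimension three, $\ep^{-1/2}(u^\ep-\ub)$ converges in law to the solution $v$ of
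\[
-\tr(\Ab D^2v)=W\cdot D\ub\quad\text{in }U,\qquad v=0\quad\text{on }\partial U,
\]
where $W$ is a vector-valued white noise. We then prove that homogenization holds for every $A$ and every weak, suitably centered drift, so that these conclusions are unconditional in that case. Finally, we give examples for which \eqref{e.err} is attained.

A formal calculation explains \eqref{e.err}. If $A=\Id$ and $G$ is the Green function of $U$, then to first order in $b$ the error is $\ep^{-1}\int_UG(x,y)\,b(y/\ep)\cdot D\ub(y)\,dy$. For a typical centered $b$, its standard deviation is of order $\err(\ep)$. This is the scaling found in \cite{AL}, with one power of $\ep$ lost to the drift.

\subsection{Method of proof and comparison to previous works}
We renormalize a single quantity $\eta(r)$, which measures how well \emph{every} bounded solution in a ball of radius $4r$ is approximated, in the concentric ball of radius $r$, by a solution of a constant-coefficient equation. Approximation in this direction underlies the regularity theories of \cite{AvL,AL}, where it is deduced from error estimates. Here it comes first. A mollification of any solution satisfies a constant-coefficient equation whose right side is local and of size $\eta$. Averaging this right side over a ball $N$ times larger reduces $\eta$ by a factor of about $\err(1/N)$.

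This power counting, and the device of allowing a few bad regions on each scale, are those of \cite{BK,SZ} and of the analyses of exit laws by Bolthausen and Zeitouni \cite{BZ} and Baur and Bolthausen \cite{BB}. Those works concern small perturbations of a homogeneous medium with a symmetric law. With our choice of $\eta$, a bad region is handled by the maximum principle alone. The iteration can then start from any scale on which $\eta$ is small, and it gives the correct exponent up to an arbitrarily small loss.

To start it from a qualitative hypothesis we need a substitute for the Krylov--Safonov estimate. We show that a tiny decay of oscillation on one scale doubles on the next. This is related to the multiscale coupling used in \cite{BCDG} for degenerate balanced walks.

To remove the loss in the exponent, we localize the error with an accuracy better than the central limit scaling. This principle comes from the theory for divergence form equations \cite{AKM,GO}. Unlike \cite{AL}, we use no Efron--Stein inequality, and so we need no product structure.

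We do not decide which strong drifts homogenize. Nor do we treat $d=2$, source terms, or stochastic integrability beyond polynomial moments.

\subsection{Assumptions}
Fix $d\ge3$ and $0<\lambda\le\Lambda$. We consider pairs $(A,b)$ of H\"older continuous fields on $\Rd$, with $A$ symmetric, such that
\[
\lambda\,\Id\le A\le\Lambda\,\Id\qquad\text{and}\qquad|b|\le\Lambda.
\]
No bound on the H\"older seminorms is required. The law $\P$ of $(A,b)$ always satisfies:
\begin{itemize}
\item[(P1)] $\P$ is invariant under translations by $\Zd$.
\item[(P2)] The restrictions of $(A,b)$ to two Borel sets at distance at least $1$ are independent.
\end{itemize}
Any finite range of dependence reduces to (P2) by a dilation. Homogenization is understood in the following sense:
\begin{itemize}
\item[(H)] There is a positive definite matrix $\Ab$ such that, for $U=B_1$ and every $g\in C(\partial B_1)$, we have $\|u^\ep-\ub\|_{L^\infty(B_1)}\to0$ in probability as $\ep\to0$.
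\end{itemize}
This determines $\Ab$ up to a scalar, which we fix by $\tr\Ab=d$.

We call $\P$ \emph{symmetric} if it is invariant under $(A,b)\mapsto(O^tA(O\,\cdot)O,\,O^tb(O\,\cdot))$ for all $O$ in a group of orthogonal matrices which preserve $\Zd$ and have no common nonzero fixed vector. The group $\{\pm\Id\}$ is an example, and so is the isotropy group of \cite{SZ}.

\subsection{Statement of main results}

\begin{theorem}\label{t.rate}
Assume {\rm(P1)}, {\rm(P2)} and {\rm(H)}. For every smooth bounded domain $U$ and $p\in[1,\infty)$ there exists $C(p,U,\P)$ such that, for every $g\in C^4(\partial U)$ and $\ep\in(0,\frac12]$,
\[
\sup_{x\in U}\E\big[|u^\ep(x)-\ub(x)|^p\big]^{1/p}\le C\|g\|_{C^4(\partial U)}\,\err(\ep).
\]
\end{theorem}

\begin{theorem}\label{t.clt}
In the setting of Theorem~\ref{t.rate}, let $d\in\{3,4\}$, and let $G_U$ be the Green function of \eqref{e.hom}. There is a symmetric matrix $Q\ge0$, depending only on $\P$, such that the following holds as $\ep\to0$.
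\begin{itemize}
\item[(i)] If $d=3$, the finite-dimensional distributions of $\ep^{-1/2}(u^\ep-\ub)$ converge to those of the centered Gaussian field on $U$ with covariance
\[
(x,x')\mapsto\int_UG_U(x,y)\,G_U(x',y)\,D\ub(y)\cdot QD\ub(y)\,dy.
\]
\item[(ii)] If $d=4$ and $x\in U$, then $\err(\ep)^{-1}(u^\ep(x)-\ub(x))$ converges in law to a centered Gaussian variable with variance $(8\pi^2)^{-1}(\det\Ab)^{-1/2}D\ub(x)\cdot QD\ub(x)$.
\end{itemize}
\end{theorem}

Hypothesis (H) is of course necessary for Theorem~\ref{t.rate}. The next result verifies it.

\begin{theorem}\label{t.weak}
Assume {\rm(P1)} and {\rm(P2)}. There exists $\delta_0(d,\lambda,\Lambda)>0$ such that:
\begin{itemize}
\item[(i)] If $|b|\le\delta_0$, there is a deterministic $\overline b\in\Rd$ with $|\overline b|\le2\delta_0$ such that $(A,b-\overline b)$ satisfies {\rm(H)}.
\item[(ii)] If $|b|\le\delta_0$ and $\P$ is symmetric, then $(A,b)$ satisfies {\rm(H)}.
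\end{itemize}
\end{theorem}

One should not expect $\overline b$ to be the mean of $b$; see the lattice examples in \cite{BSZ}. For special equations $Q$ may vanish, but \eqref{e.err} cannot be improved in general.

\begin{theorem}\label{t.sharp}
Let $b_0(x)=\sum_{z\in\Zd}\omega_z\zeta(x-z)$, where the $\omega_z$ are independent and uniform on $\{-1,1\}^d$, and $\zeta\in C_c^\infty(B_{1/4})$ is radial with $\int\zeta=1$. For all sufficiently small $\delta>0$, the pair $(\Id,\delta b_0)$ satisfies {\rm(H)} with $\Ab=\Id$, and:
\begin{itemize}
\item[(i)] if $d\in\{3,4\}$, then $Q$ is positive definite, and $\delta^{-2}Q\to\Id$ as $\delta\to0$;
\item[(ii)] if $d\ge5$, $U=B_1$ and $g(x)=x_1$, then $\sup_x\E|u^\ep(x)-\ub(x)|\ge c(\P)\,\ep$ with $c(\P)>0$.
\end{itemize}
\end{theorem}

As for the second-order correctors of \cite{AL}, stationary correctors exist above dimension four.

\begin{corollary}\label{c.corr}
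Assume {\rm(P1)}, {\rm(P2)}, {\rm(H)} and $d\ge5$. For each $e\in\Rd$ there is a $\Zd$--stationary field $\phi$, with finite moments of all orders, such that $\tr(AD^2\phi)+b\cdot(e+D\phi)=0$ in $\Rd$ almost surely.
\end{corollary}

\subsection{Outline of the paper}
Section~\ref{s.prelim} introduces $\eta$ and a companion quantity $\pi$ which controls boundary behavior. In Section~\ref{s.qual} we show that (H) makes both tend to zero. Section~\ref{s.rg} contains the renormalization argument, and Section~\ref{s.almost} deduces an almost optimal error estimate. Section~\ref{s.cg} isolates the leading part of the error, and Section~\ref{s.opt} proves Theorems~\ref{t.rate} and~\ref{t.clt} and Corollary~\ref{c.corr}. Theorems~\ref{t.weak} and~\ref{t.sharp} are proved in Section~\ref{s.weak}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation}
Put $L:=\tr(AD^2)+b\cdot D$. A \emph{solution} is a classical solution of $Lu=0$, and $H_Vg$ is the solution in $V$ with boundary values $g$. Constants $C,c>0$ depend on $d,\lambda,\Lambda$ and on the exponents under discussion. When (H) is assumed, we enlarge $[\lambda,\Lambda]$ to contain the spectrum of $\Ab$. From Proposition~\ref{p.eta} through Section~\ref{s.opt}, constants may also depend on $\P$ and $U$.

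We write $\|\cdot\|_p$ for the norm of $L^p(\P)$, and $X=\O(t)$ if $\|X\|_p\le C_pt$ for every $p<\infty$. An exponent $a+$ means that the bound holds for every exponent larger than $a$, with a constant depending on that exponent. If centered random variables $X_i$ can be divided into a bounded number of independent families, then Rosenthal's inequality gives, for $p\ge2$,
\begin{equation}\label{e.ros}
\Big\|\sum X_i\Big\|_p\le C\Big(\sum\|X_i\|_2^2\Big)^{1/2}+C\Big(\sum\|X_i\|_p^p\Big)^{1/p}\le C\Big(\sum\|X_i\|_p^2\Big)^{1/2}.
\end{equation}

\subsection{Constant-coefficient operators}
For $q=(a,\beta)$ let $L_q:=\tr(aD^2)+\beta\cdot D$. Under (H) we put $\overline q:=(\Ab,0)$ and $\Lb:=L_{\overline q}$. We call $q$ \emph{admissible at scale $r$} if $\frac12\lambda\,\Id\le a\le2\Lambda\,\Id$ and $r|\beta|\le2$. In that case the Green function $\Gamma_q$ of $-L_q$ in $\Rd$ satisfies
\begin{equation}\label{e.green}
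\Gamma_q(x)\ge c|x|^{2-d}\quad\text{and}\quad|D^j\Gamma_q(x)|\le C_j|x|^{2-d-j}\qquad\text{for }|x|\le100r,\ j\geq0.
\end{equation}
Fix a radial $\chi_0\in C_c^\infty(B_{1/2})$ equal to $1$ near the origin, and let $k=k_{q,r}$ be the sum of the Dirac mass at the origin and $L_q(\chi_0(\cdot/r)\Gamma_q)$. Then $k$ is smooth and supported in $B_{r/2}$, with $|D^jk|\le C_jr^{-d-j}$. It has the mean value property
\[
(k*h)(x)=h(x)\qquad\text{whenever }L_qh=0\text{ in }B_{r/2}(x).
\]

\subsection{The approximation error}
For $r\ge1$ define
\[
\eta(x,r;q):=\sup_u\,\inf_h\,\|u-h\|_{L^\infty(B_r(x))}\in[0,1].
\]
Here $u$ ranges over the solutions in $B_{4r}(x)$, continuous up to the boundary, with $|u|\le1$, and $h$ ranges over the functions with $L_qh=0$ in $B_r(x)$. This random variable depends only on the coefficients in $B_{4r}(x)$. We abbreviate $\|\eta(r;q)\|_p:=\sup_x\|\eta(x,r;q)\|_p$.

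The \emph{grid of scale $r$} is $(4\sqrt d)^{-1}r\Zd$. Given $r$ and $q$ admissible at scale $r$, we put $\xi(x):=\eta(z,r;q)$, where $z$ is a nearest grid point to $x$. Since $|x-z|\le r/8$, the mean value property shows that every solution $u$ in $B_{5r}(x)$ satisfies
\begin{equation}\label{e.moll}
|u-k*u|(x)+r^2|L_q(k*u)|(x)\le C\xi(x)\osc_{B_{5r}(x)}u.
\end{equation}
We introduce the random linear functional
\begin{equation}\label{e.T}
T_xg:=\big((L_qk)*H_{B_{5r}(x)}g\big)(x),\qquad\text{so that}\qquad|T_xg|\le Cr^{-2}\xi(x)\osc_{B_{5r}(x)}g.
\end{equation}
It depends only on the coefficients in $B_{5r}(x)$, and $T_xu=L_q(k*u)(x)$ if $u$ is a solution there. Applying it to functions of $y$, we define the stationary fields
\[
\widehat\beta(x):=T_x[y-x],\qquad\widehat a(x):=\tfrac12T_x[(y-x)\otimes(y-x)].
\]
They satisfy $|\widehat a|+r|\widehat\beta|\le C\xi$. Let $\langle\cdot\rangle$ denote the expectation of the average over a period cell. The \emph{renormalization map} is
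\[
\mathcal R_r(q):=\big(a-\langle\widehat a\rangle,\ \beta-\langle\widehat\beta\rangle\big).
\]
We often rescale so that $r=1$. The period is then $1/r$, and the range of dependence of the coefficients is at most $1$.

\subsection{Boundary behavior}
The quantity $\eta$ says nothing about how boundary values are attained. We call $B_r(z)$ \emph{accessible} if the solution in $B_{20r}(z)\setminus\overline B_r(z)$ which equals $1$ on the inner sphere and $0$ on the outer one is at least $c_0$ in $B_{10r}(z)\setminus \overline B_r(z)$. We put
\[
\pi(r):=\sup_z\P\big[B_r(z)\text{ is not accessible}\big].
\]
The constant $c_0(d,\lambda,\Lambda)>0$ is chosen small enough for Step 1 of Proposition~\ref{p.qual}. We also require that the property hold with $2c_0$ for every operator with ellipticity constants $\frac12\lambda,2\Lambda$ and drift bounded by $2/r$. This is possible by the usual barrier $|x|^{-m}$.

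Suppose that $B_r(z)$ is accessible, that its closure is disjoint from a domain $V$, and that $u$ is a solution in $V$ with $u\le f$ on $\partial V$ for a Lipschitz function $f$. Comparison in $V\cap B_{20r}(z)$ gives
\begin{equation}\label{e.growth}
u-f\le(1-c_0)\sup_{V\cap B_{20r}(z)}(u-f)_++Cr\Lip f\qquad\text{in }V\cap B_{10r}(z).
\end{equation}

\begin{lemma}\label{l.comp}
Let $q$ be admissible at scale $r$, and rescale so that $r=1$. Let $M\ge C$, and let $V$ be $B_M$ or $B_{20M}\setminus\overline B_M$. Suppose that $\xi\le M^{-3}$ in $V$, and let $h$ be $1$-Lipschitz on $\overline V$ with $L_qh\le0$ in $V$. Let $Z$ be the set of grid points $z\in B_{30M}$ for which $B_1(z)$ is not accessible.
\begin{itemize}
\item[(i)] If $Z$ is empty, then $H_Vh\le h+C$.
\item[(ii)] If $Z\subseteq B_{50}(z_0)$ for some $z_0\in B_{30M}$, and $q$ is admissible at scale $M$, then $H_Vh\le h+CM^{2/3}$.
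\end{itemize}
\end{lemma}

\begin{proof}
Let $u:=H_Vh$. In case (i) let $\Phi:=0$ and $B:=\emptyset$. In case (ii) let $K:=M^{1/3}$, $B:=\overline B_K(z_0)$ and
\[
\Phi:=50M\min\Big\{1,\ \Gamma_q(\cdot-z_0)\big/\inf_{B_K}\Gamma_q\Big\}.
\]
Then $L_q\Phi\le0$, and $\Lip\Phi\le CM/K$ in $B_{30M}$ by \eqref{e.green}. Put $w:=u-h-\Phi$ and $S:=\sup_Vw_+$. Since $|u-h|\le40M$, we have $w\le0$ in $V\cap B$.

If $y\in V\setminus B$ is within distance $5$ of $\partial V$, there is a grid point $z\notin Z$ with $|y-z|<10$ and $\overline B_1(z)\cap V=\emptyset$. By \eqref{e.growth}, $w(y)\le(1-c_0)S+C(1+\Lip\Phi)$.

In the remaining part $V'$ of $V$, \eqref{e.moll} gives $|u-k*u|+|L_q(k*u)|\le CM^{-2}$. We apply the maximum principle in $V'$ to $k*u-h-\Phi+CM^{-2}(\nu\cdot x)^2$, where $\nu$ is a unit vector orthogonal to $\beta$. This yields $S\le(1-c_0)S+C(1+\Lip\Phi)$, and (i) follows.

In case (ii) we obtain $S\le CM/K$. Outside $B_{K^2}(z_0)$ we have $\Phi\le CM/K$, and hence $u\le h+CM/K$. The maximum principle for $u$ in $V\cap B_{K^2}(z_0)$ then gives $u\le h+CM/K+CK^2$ in all of $V$.
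\end{proof}

Apply (ii) in the annulus, with $h$ equal to $-cM$ times the $L_q$--harmonic function with boundary values $1$ and $0$. It shows that $B_M$ is accessible. If $Z$ is not contained in a ball as in (ii), it contains two points at distance at least $50$, and the corresponding events are independent. Thus, for $M\ge C$ and $q$ admissible at scale $Mr$,
\begin{equation}\label{e.pirec}
\pi(Mr)\le CM^{2d}\pi(r)^2+CM^d\sup_x\P\big[\eta(x,r;q)>M^{-3}\big].
\end{equation}

\section{Regularity from qualitative homogenization}\label{s.qual}

Hypothesis (H) concerns fixed boundary data, whereas $\eta$ involves all bounded solutions. The next proposition passes from one to the other.

\begin{proposition}\label{p.qual}
Assume {\rm(H)}. Then $\pi(r)\to0$ and $\|\eta(r;\overline q)\|_p\to0$ as $r\to\infty$, for every $p<\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We prove the first claim. Let $\overline H$ denote $\Lb$--harmonic extension. We have
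\begin{equation}\label{e.fwd}
\sup_x\E\Big[\sup_{\Lip g\le1/r}\big\|H_{B_r(x)}g-\overline H_{B_r(x)}g\big\|_{L^\infty}\Big]\to0\qquad\text{as }r\to\infty.
\end{equation}
Indeed, by compactness, the density of $\Lb$--harmonic polynomials in $C(\partial B_1)$ and the maximum principle, it suffices to take $g=P((\cdot-x)/r)$ for one such polynomial $P$. By (H) and (P1), with probability tending to one this $g$ is uniformly close to a solution in $B_{2r}(z)$, where $z\in\Zd$ is nearest to $x$. The maximum principle then gives \eqref{e.fwd}.

Now let $u\ge0$ be a supersolution in $B_{20r}(z)$ with $u\ge m$ in $B_{r/4}(y)$, where $y\in B_{11r}(z)$, and let $|y'-y|=r/2$. Compare $u$ in $B_{r/2}(y')$ with the solution whose boundary data is a Lipschitz bump supported in $B_{r/4}(y)$. By \eqref{e.fwd}, $u\ge cm$ in $B_{r/4}(y')$ on an event of probability tending to one. Chains of a bounded number of such balls lead from $B_r(z)$ to every point of $B_{10r}(z)$. Hence $\pi(r)\to0$ if $c_0$ is small.

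\smallskip
\emph{Step 2.} Fix $K\geq4$ so large that every $\Lb$--harmonic $h:B_{K/2}\to[0,1]$ has $\osc_{B_1}h\le\frac1{20}$. Let $\theta(x,r)$ be the largest number such that all bounded solutions in $B_{Kr}(x)$ satisfy
\[
\osc_{B_r(x)}u\le(1-\theta(x,r))\osc_{B_{Kr}(x)}u.
\]
By the Krylov--Safonov estimate, $\theta(x,r)$ has a positive deterministic lower bound on each bounded range of $r$.

We claim that for every integer $J\ge1$ and $t\in(0,1)$ there exist $M$ and events $E_r$, with $\P[E_r]\to1$, on which the following holds with $R:=Mr$. Let $\theta\in(0,1)$, and suppose that $\theta(z,r)\ge\theta$ for all grid points $z\in B_{KR}$ outside one ball $B_{3Kr}(z_0)$. Then for every solution $u:B_{KR}\to[0,1]$ there exist an $\Lb$--harmonic $h:B_{KR/2}\to[0,1]$ and $\sigma\le1$ such that
\begin{equation}\label{e.sand}
\sigma(h-t)\le u\le\sigma(h+t)+1-\sigma\ \text{ in }B_{KR/2},\qquad\sigma\ge(1-t)^J\big(1-(1-\theta)^J\big).
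\end{equation}
The same holds, uniformly, for balls with any center.

To prove this, let $B^j$ be the ball of radius $KR(1-\frac j{4J})$ about the origin, and set
\[
s_j:=1-\sup\Big\{\osc_{B_{Kr}(y)}u:B_{Kr}(y)\subseteq B^{2j}\Big\},\qquad\sigma_j:=\theta+(1-\theta)s_j.
\]
Fix $0\le j<J$. If $M$ is large, then $\osc_{B_{r/2}(x)}u\le1-\sigma_j$ for all $x\in\partial B^{2j+1}\setminus B_{4Kr}(z_0)$. Let $g$ be the standard mollification, with radius $r/4$, of $y\mapsto\min\{1,\sigma_j^{-1}\inf_{B_{r/4}(y)}u\}$. Let $\chi$ be a cutoff equal to $1$ on $B_{4Kr}(z_0)$ and supported in $B_{5Kr}(z_0)$. Both take values in $[0,1]$ and have Lipschitz constant at most $C/r$, and
\[
\sigma_jg\le u\le\sigma_j(g+\chi)+1-\sigma_j\qquad\text{on }\partial B^{2j+1}.
\]
Let $E_r$ be the event that, on each of the balls $B^{2j+1}$, the extensions $H$ and $\overline H$ of every $C/r$--Lipschitz function differ by at most $t/10$. By \eqref{e.fwd}, $\P[E_r]\to1$ for fixed $M$. If $M$ is large in terms of $J$ and $t$, then $\overline H_{B^{2j+1}}\chi\le t/10$ in $B^{2j+2}$, and $h:=\overline H_{B^{2j+1}}g$ oscillates by at most $t/3$ on each ball of radius $Kr$ in $B^{2j+2}$. On $E_r$ we thus have
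\[
\sigma_j\big(h-\tfrac t3\big)\le u\le\sigma_j\big(h+\tfrac t3\big)+1-\sigma_j\ \text{ in }B^{2j+2},\qquad\text{and so}\qquad s_{j+1}\ge(1-t)\sigma_j.
\]
By induction $\sigma_j\ge(1-t)^j(1-(1-\theta)^{j+1})$. Taking $j=J-1$ gives \eqref{e.sand}.

\smallskip
\emph{Step 3.} Take $J=8$ and $t=\frac1{100}$. Then \eqref{e.sand} implies
\[
\theta(0,R)\ge\tfrac45\big(1-(1-\theta)^8\big)\ge\min\{2\theta,\tfrac12\}.
\]
Put $P(r,\theta):=\sup_x\P[\theta(x,r)<\theta]$. Values of $\theta(\cdot,r)$ at distance at least $3Kr$ are independent, so
\[
P\big(Mr,\min\{2\theta,\tfrac12\}\big)\le CM^{2d}P(r,\theta)^2+o(1)\qquad\text{as }r\to\infty,
\]
uniformly in $\theta$. Let $0<\tau\le(2CM^{2d})^{-1}$, and choose $r_0$ so that the last term is at most $\tau/2$ for $r\ge r_0$. There is $\theta_0>0$ with $P(r,\theta_0)=0$ for $r\in[r_0,Mr_0]$. For such $r$, induction gives $P(M^nr,\min\{2^n\theta_0,\frac12\})\le\tau$ for all $n$. Hence $P(r,\frac12)\to0$.

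Finally, apply Step 2 with $\theta=\frac12$ and arbitrary $J,t$. Its hypothesis now holds with probability tending to one, and \eqref{e.sand} gives $\eta(x,KR/4;\overline q)\le2(t+1-\sigma)$. This is as small as we wish if $J$ is large and then $t$ is small.
\end{proof}

\section{Renormalization}\label{s.rg}

Throughout the rest of the paper,
\[
\gamma:=\tfrac12\ \text{ if }d=3,\qquad\gamma:=0\ \text{ if }d\ge4.
\]
We begin with the linear estimate responsible for the gain.

\begin{lemma}\label{l.cancel}
Let $p\ge2d$ and $2\le N\le r$, and let $\Gamma$ satisfy the upper bounds of \eqref{e.green} for $|x|\le100N$. Let $\sigma$ be a bounded $r^{-1}\Zd$--stationary field with range of dependence $11$, such that $\langle\sigma\rangle=0$ and $\sup_x\|\sigma(x)\|_p\le e$. If $\varphi$ is deterministic and $|\varphi|+N|D\varphi|\le1$, then
\[
\Big\|\sup_{B_N}\big|\Gamma*(\one_{B_N}\varphi\sigma)\big|\Big\|_p\le CN^{\gamma+d/p}(\log N)^{1/2}e.
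\]
\end{lemma}

\begin{proof}
The function $\E\sigma$ has period $1/r$ and mean zero, and $\Gamma(x-\cdot)\one_{B_N}\varphi$ has total variation at most $CN$. By the Poincar\'e inequality on each cell, $\E\sigma$ contributes at most $CNe/r\le Ce$.

Let $w:=\Gamma*(\one_{B_N}\varphi(\sigma-\E\sigma))$. Splitting the integral into unit cubes and using \eqref{e.ros}, we get for $x\in B_{N+1}$
\[
\|w(x)\|_p+\|Dw(x)\|_p\le Ce\Big(\sum_{j\in\Zd\cap B_{CN}}(1+|j|)^{4-2d}\Big)^{1/2}\le CN^\gamma(\log N)^{1/2}e.
\]
We conclude by Morrey's inequality, $\sup_{B_N}|w|^p\le C\int_{B_{N+1}}(|w|^p+|Dw|^p)$.
\end{proof}

The next proposition is the core of the paper. It does not assume (H), and the size of $b$ plays no role in it.

\begin{proposition}\label{p.step}
Let $p\ge2d$ and $C\le N\le r$. Let $q=(a,\beta)$ be admissible at scale $Nr$, with $\|\eta(r;q)\|_p\le e\le N^{-12}$. Then $q'=(a',\beta'):=\mathcal R_r(q)$ satisfies
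\[
|a'-a|+r|\beta'-\beta|\le Ce\qquad\text{and}\qquad\|\eta(Nr;q')\|_p\le CN^{\gamma-1+d/p}(\log N)^{1/2}e.
\]
\end{proposition}

\begin{proof}
The first bound follows from \eqref{e.T}. It implies that $\Gamma_{q'}$ also satisfies \eqref{e.green} at scale $Nr$. We rescale so that $r=1$ and estimate $\eta':=\eta(0,N;q')$. Other centers are treated in the same way.

\smallskip
\emph{Step 1.} We reduce to one bad region. Let $m:=\sup_{B_{3N}}\xi$, so that $\|m\|_p\le CN^{d/p}e$. Let $E$ be the event that $\{x\in B_{3N}:\xi(x)>N^{-5}\}$ is contained in some ball $B:=B_{20}(z)$. By (P2) and Markov's inequality, $\P[E^c]\le CN^{2d}(N^5e)^{2p}$. Therefore
\[
\|\eta'\one_{E^c}\|_p\le CN^{11}e^2\le Ce/N.
\]
From now on we work on $E$, with a solution $u$ in $B_{4N}$ such that $|u|\le1$.

\smallskip
\emph{Step 2.} A first approximation. Set
\[
v:=k*u,\qquad F:=L_qv,\qquad h:=v+\Gamma_q*(\one_{B_{3N}}F),\qquad\omega:=\osc_{B_{25}(z)\cap B_{4N}}u.
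\]
Then $L_qh=0$ in $B_{3N}$. By \eqref{e.moll} and \eqref{e.green}, for $x\in B_{3N}$,
\begin{equation}\label{e.first}
|u-h|(x)\le C\min\big\{N^2m,\ N^{-3}+\omega(1+|x-z|)^{2-d}\big\}.
\end{equation}
In particular $|h|\le C$, and so $|D^jh|\le CN^{-j}$ in $B_{5N/2}$ for $j\le3$. We claim that
\begin{equation}\label{e.second}
|u-h|\le C/N\qquad\text{in }B_{3N/2}.
\end{equation}
If $z\notin B_{2N}$, this follows from \eqref{e.first}. If $z\in B_{2N}$, the maximum principle for $u$ and \eqref{e.first} give, for $25\le M\le N/2$,
\[
\omega\le\osc_{\partial B_M(z)}u\le CM/N+CM^{2-d}\omega.
\]
Taking $M$ to be a large constant, we find $\omega\le C/N$, and \eqref{e.second} follows.

By \eqref{e.second}, $\osc_{B_5(x)}u\le C/N$ for $x\in B_N$. Hence \eqref{e.moll} gives $|u-v|\le Cm/N$ in $B_N$.

\smallskip
\emph{Step 3.} We linearize. For $x\in B_N$ we have $F(x)=T_xh+T_x(u-h)$. Outside $B$ the second term is at most $CN^{-5}\cdot N^2m$, by \eqref{e.first}. In $B$ it is at most $Cm/N$, by \eqref{e.second}. Taylor's formula for $h$ then yields
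\[
\big|F-\widehat\beta\cdot Dh-\tr(\widehat aD^2h)\big|\le Cm\big(N^{-3}+N^{-1}\one_B\big)\qquad\text{in }B_N.
\]
Since $v-h=k*(u-h)$ in $B_{2N}$, the first two derivatives of $v-h$ are at most $CN^2m$ in $B_N$. Hence $|(L_{q'}-L_q)(v-h)|\le CeN^2m\le CmN^{-3}$. It follows that
\[
|L_{q'}v-\Sigma|\le Cm\big(N^{-3}+N^{-1}\one_B\big),\qquad\Sigma:=(\widehat\beta-\langle\widehat\beta\rangle)\cdot Dh+\tr\big((\widehat a-\langle\widehat a\rangle)D^2h\big).
\]
The function $h':=v+\Gamma_{q'}*(\one_{B_N}L_{q'}v)$ satisfies $L_{q'}h'=0$ in $B_N$, and
\[
\sup_{B_N}|u-h'|\le Cm/N+\sup_{B_N}\big|\Gamma_{q'}*(\one_{B_N}\Sigma)\big|.
\]

\smallskip
\emph{Step 4.} The function $h$ is random and depends on $u$. To remove this dependence, we use the mean value property at scale $N$:
\[
D^jh(x)=\int_{B_{2N}}D^jk_{q,N}(x-y)h(y)\,dy\qquad(x\in B_N).
\]
Since $|h|\le C$, the last supremum in Step 3 is bounded, for all $u$ at once, by a sum of a bounded number of terms
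\[
CN^{-d-1}\int_{B_{2N}}\sup_{B_N}\big|\Gamma_{q'}*(\one_{B_N}\varphi_y\sigma)\big|\,dy.
\]
Here $\sigma$ is an entry of $\widehat\beta-\langle\widehat\beta\rangle$ or $\widehat a-\langle\widehat a\rangle$, and $\varphi_y$ is deterministic with $|\varphi_y|+N|D\varphi_y|\le1$. Minkowski's inequality and Lemma~\ref{l.cancel} complete the proof.
\end{proof}

We now iterate. The drift $\beta$, measured in units of the current scale, is the only unstable parameter.

\begin{lemma}\label{l.flow}
Let $0<\alpha<1-\gamma$ and $p\ge2d$ with $d/p<1-\gamma-\alpha$. For every sufficiently large $N$ there is $e_*(N)>0$ such that the following holds. Let $R_0\ge N$ and $q_0=(a_0,0)$, with $\lambda\,\Id\le a_0\le\Lambda\,\Id$ and $\|\eta(R_0;q_0)\|_p\le e\le e_*$. Define
\[
R_n:=N^nR_0,\qquad q_{n+1}=(a_{n+1},\beta_{n+1}):=\mathcal R_{R_n}(q_n),\qquad y_n:=R_n\beta_n,
\]
and stop this flow at the first $n$ with $|y_n|>1/N$. Up to and including that index, $q_n$ is admissible at scale $R_n$ and
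\begin{equation}\label{e.flow}
\|\eta(R_n;q_n)\|_p\le eN^{-\alpha n},\qquad|y_n-Ny_{n-1}|\le CNe\quad(n\geq1).
\end{equation}
If the flow never stops, then $a_n$ has a limit $a$, and
\begin{equation}\label{e.flowlim}
\|\eta(r;(a,0))\|_p\le C(N)\,e\,(r/R_0)^{-\alpha}\qquad\text{for }r\ge2R_0.
\end{equation}
\end{lemma}

\begin{proof}
Choose $N$ so that the factor in Proposition~\ref{p.step} is at most $N^{-\alpha}$. Then \eqref{e.flow} and admissibility follow by induction, together with $|a_{n+1}-a_n|+R_n|\beta_{n+1}-\beta_n|\le CeN^{-\alpha n}$. If the flow never stops, then $\beta_n\to0$, and summing these bounds gives $|a_n-a|+|y_n|\le CeN^{-\alpha n}$.

Let $2R_n\le r\le2R_{n+1}$, and let $u$ be a solution in $B_{4r}(x)$ with $|u|\le1$. By \eqref{e.moll}, the function $v:=k_{q_n,R_n}*u$ satisfies
\[
|u-v|+R_n^2|\tr(aD^2v)|\le C\big(\xi+|a_n-a|+|y_n|\big)\qquad\text{in }B_r(x).
\]
Correcting $v$ by a Newtonian potential gives \eqref{e.flowlim}.
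\end{proof}

From now until the end of Section~\ref{s.opt} we assume (H) and write $\eta(x,r):=\eta(x,r;\overline q)$ and $k_r:=k_{\overline q,r}$. The kernel $k_r$ is even, and $k_r=r^{-d}k_1(\cdot/r)$.

\begin{proposition}\label{p.eta}
For all $x\in\Rd$, $r\ge1$ and $K<\infty$,
\begin{equation}\label{e.eta}
\eta(x,r)=\O(r^{\gamma-1+})\qquad\text{and}\qquad\pi(r)\le C_Kr^{-K}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\alpha,p,N$ as in Lemma~\ref{l.flow}, and a small $e\le e_*$. By Proposition~\ref{p.qual} we may start the flow from $q_0=\overline q$ at any large $R_0$.

Suppose that it stops at $n$, and let $\nu:=\beta_n/|\beta_n|$. If $R_0$ is large, then by \eqref{e.fwd} and \eqref{e.flow} the following has positive probability: the solution $H_{B_{4R_n}}(\nu\cdot x)$ is within $eR_n$ of $\nu\cdot x$, and within $CeR_n$ of an $L_{q_n}$--harmonic function $h$ in $B_{R_n}$. Integrating $L_{q_n}(\nu\cdot x-h)=|\beta_n|$ against a bump function gives $|y_n|\le Ce$. This contradicts $|y_n|>1/N$ if $e$ is small.

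Thus \eqref{e.flowlim} holds. The same argument with a quadratic polynomial $P$ in place of $\nu\cdot x$, on scales tending to infinity, shows that $\Lb P=0$ implies $\tr(aD^2P)=0$. So $a$ is a multiple of $\Ab$, which gives the first bound.

Now \eqref{e.pirec} with a fixed $M$ reads $\pi(Mr)\le C\pi(r)^2+C_Kr^{-K}$. Since $\pi(r)\to0$, we have $\pi(Mr)\le\frac12M^{-K}\pi(r)+C_Kr^{-K}$ for large $r$, and the second bound follows.
\end{proof}

In the next three sections, (H) is used only through \eqref{e.eta}.

\section{Almost optimal error estimates}\label{s.almost}

Let $R:=1/\ep$ and $V:=RU$, and put $\dd(x):=\dist(x,\partial V)$. Let $h$ be deterministic and $1$-Lipschitz on $\overline V$, with $\Lb h=0$ in $V$. Set
\[
u:=H_Vh,\qquad w:=u-h.
\]
We will use the following barrier. If $-\Lb\psi=1/R$ in $V$ and $\psi=0$ on $\partial V$, then by Hopf's lemma, for $s\in(0,1)$,
\begin{equation}\label{e.barrier}
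c\,\dd^s\le\psi^s\le C\dd^s\qquad\text{and}\qquad-\Lb(\psi^s)\ge c\,\dd^{s-2}.
\end{equation}
It is important in the next estimate that the small loss is a power of $r$ and not of $R$.

\begin{proposition}\label{p.almost}
For all $x\in\overline V$ and $r\ge1$, we have $\osc_{V\cap B_r(x)}w=\O(r^{\gamma+})$.
\end{proposition}

\begin{proof}
Fix $s\in(\gamma,1)$.

\smallskip
\emph{Step 1.} Fix $x_0\in\partial V$ and a large constant $C_*$. Let $\X$ be the least integer $t\ge C_*$ such that
\[
\eta(z,r)\le r^{s-1}\ \text{ and }\ B_r(z)\text{ is accessible}
\]
for all $z\in\Zd$ and all integers $r\ge\frac1{10}(t+|z-x_0|)^s$. By \eqref{e.eta} and a union bound, $\X=\O(1)$. In Steps 2 and 3 we show that
\begin{equation}\label{e.bdry}
|w|\le C\ell\ \text{ in }V,\qquad\text{where }\ell(x):=(\X+|x-x_0|)^s.
\end{equation}
We have $\Lip\ell\le C_*^{s-1}$ and $[\ell]_{C^{0,s}}\le1$. By the boundary H\"older estimate, the $\Lb$--harmonic extension $\Psi$ of $\ell|_{\partial V}$ satisfies $|\Psi-\ell|\le C\dd^s$. Define the finite quantities
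\[
\Theta:=1+\sup_V\frac{|w|}{\dd+\ell},\qquad S:=\sup_{\{\dd\le\ell\}}\frac{|w|}\ell\le2\Theta.
\]

\smallskip
\emph{Step 2.} The region $\{\dd\ge\ell\}$. Let $\rho$ be a regularized distance, with $c\,\dd\le\rho\le\dd/20$ and $|D\rho|+\dd|D^2\rho|\le C$. Set $v(x):=(k_{\rho(x)}*w)(x)$. This operation reproduces $\Lb$--harmonic functions, and its kernel has $j$th derivatives in $x$ bounded by $C\dd^{-d-j}$ for $j\le2$.

If $\dd(x)\ge\ell(x)$, we use the bound on $\eta(z,r)$ with $z\in\Zd$ nearest to $x$ and $r=\lfloor\dd(x)/8\rfloor$. Since $\osc_{B_{4r}(z)}u\le C\Theta\dd(x)$, we obtain
\[
|v-w|+\dd^2|\Lb v|\le C\Theta\dd^s\qquad\text{in }\{\dd\ge\ell\}.
\]
In particular $|v|\le S\Psi+C\Theta\dd^s$ on $\{\dd=\ell\}$. Comparing $\pm v$ with $S\Psi+C\Theta\psi^s$ gives
\begin{equation}\label{e.bulk}
|w|\le S\ell+C\Theta\dd^s\qquad\text{in }V.
\end{equation}

\smallskip
\emph{Step 3.} The region $\{\dd\le\ell\}$. Let $\dd(y)\le\ell(y)$ and $r:=\lceil\ell(y)\rceil$. If $r\ge cR$, then $|w(y)|\le CR\le C\ell(y)$. Otherwise the exterior ball condition provides $z\in\Zd$ with $|z-y|\le4r$ and $\overline B_r(z)\cap V=\emptyset$. This ball is accessible, and $\ell\le(1+\frac{c_0}2)\ell(y)$ in $B_{20r}(z)$ if $C_*$ is large. By \eqref{e.growth} and \eqref{e.bulk},
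\[
|w(y)|\le\big(1-\tfrac{c_0}2\big)S\ell(y)+C\Theta\ell(y)^s+C\ell(y).
\]
Since $\ell\ge C_*^s$, this gives $S\le C+C\Theta C_*^{s(s-1)}$. By \eqref{e.bulk}, $\Theta$ satisfies a bound of the same form. For $C_*$ large we conclude that $\Theta+S\le C$. Now \eqref{e.bdry} follows from \eqref{e.bulk}, because $\dd^s\le\ell$.

Choosing $x_0$ nearest to $x$, we have proved the proposition for $r\ge\dd(x)$.

\smallskip
\emph{Step 4.} Interior balls. Let $\X'=\O(1)$, $\X'\geq1$, be such that $\eta(x,r)\le r^{s-1}$ for all dyadic $r\ge\X'$. Put $\omega(r):=\osc_{B_r(x)}w$. For dyadic $r$ with $4\X'\le r\le\dd(x)$ and dyadic $\theta\le\frac18$, the gradient estimate for $\Lb$--harmonic functions gives
\[
\omega(\theta r)\le C\theta\,\omega(r)+Cr^{s-1}\big(\omega(r)+r\big).
\]
Fix $\theta$ small. Then $(\theta r)^{-s}\omega(\theta r)\le\frac12r^{-s}\omega(r)+C$ provided $r\ge C\X'$. Iterating, we find that for $1\le r\le\dd(x)$,
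\[
\omega(r)\le C(r+\X')^s\big(1+\dd(x)^{-s}\omega(\dd(x))\big)=\O(r^s).\qedhere
\]
\end{proof}

\section{The coarse-grained equation}\label{s.cg}

A \emph{test function at scale $\rho$} is a deterministic smooth function $\varphi$, scalar or vector-valued, supported in a ball $B_\rho(z)$, with $|D^j\varphi|\le C_j\rho^{-d-j}$ for all $j$. We always take $\rho\ge C$.

We use a second scale $r<\rho$ and put $N:=\rho/r$. We call $r$ \emph{adapted} to $\rho$ if $r\simeq\rho^{12/13}$, that is, if $N\simeq\rho^{1/13}\simeq r^{1/12}$, where $\simeq$ means equality up to constant factors. Let $T_x$ and $\widehat\beta_r$ be as in Section~\ref{s.prelim}, for $q=\overline q$ and scale $r$, and define
\[
Y_r(F):=\sum_{x\in\Zd}F(x)\cdot\big(\widehat\beta_r(x)-\E\widehat\beta_r(x)\big),\qquad\kappa:=\tfrac1{30}.
\]
By \eqref{e.T} and \eqref{e.eta},
\begin{equation}\label{e.Tbound}
\sup\Big\{|T_xg|:\osc_{B_{5r}(x)}g\le1\Big\}=\O(r^{\gamma-3+}).
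\end{equation}
The next proposition says that, on large scales, a solution feels the environment only through the local random drift $\widehat\beta_r$.

\begin{proposition}\label{p.cg}
Let $h$ be deterministic, with $\Lb h=0$ and $|Dh|\le C$ in $B_{8\rho}(z)$. Let $u$ be a solution in that ball, continuous up to the boundary, with $\osc(u-h)=\O(\rho^{\gamma+})$. If $\varphi$ is a test function at scale $\rho$ supported in $B_\rho(z)$ and $r$ is adapted to $\rho$, then
\[
\int\varphi\,\Lb u=Y_r(\varphi Dh)+\O\big(\|D^3h\|_{L^\infty(B_\rho(z))}+\rho^{\gamma-2-\kappa}\big).
\]
\end{proposition}

\begin{proof}
In the first two steps we assume only that $5\le N\le Cr^{1/6}$.

\smallskip
\emph{Step 1.} We show that
\begin{equation}\label{e.loc}
\int\varphi\,\Lb u=\sum_{x\in\Zd}\varphi(x)T_xh+\O(N^{-1}\rho^{\gamma-2+}).
\end{equation}
We have $\sum_x\varphi(x)T_xu=\int\widetilde\varphi\,\Lb u$, where $\widetilde\varphi:=\sum_x\varphi(x)k_r(x-\cdot)$. By Poisson summation, $\widetilde\varphi-\varphi*k_r$ and its derivatives are smaller than any power of $1/r$. As $\int k_r=1$, it follows that $|D^2(\widetilde\varphi-\varphi)|\le CN^{-1}\rho^{-d-2}$. Integrating by parts,
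\[
\Big|\int(\varphi-\widetilde\varphi)\,\Lb u\Big|\le CN^{-1}\rho^{-2}\eta(z,2\rho)\osc_{B_{8\rho}(z)}u=\O(N^{-1}\rho^{\gamma-2+}).
\]
Moreover $T_x(u-h)=\O(r^{\gamma-3}\rho^{\gamma+})=\O(N^2r^{\gamma-1}\rho^{\gamma-2+})$ by \eqref{e.Tbound}, and $N^2r^{\gamma-1}\le C/N$. This proves \eqref{e.loc}.

\smallskip
\emph{Step 2.} We expand $h$. Let $P_{j,x}$ be the term of degree $j$ in the Taylor series of $h(x+\cdot)$. It is a homogeneous $\Lb$--harmonic polynomial with coefficients at most $C|D^jh(x)|\le C\rho^{1-j}$. By \eqref{e.Tbound}, its contribution to $T_xh$ is
\begin{equation}\label{e.taylor}
\O(r^{\gamma+j-3+}\rho^{1-j})=\O(N^{3-j-\gamma}\rho^{\gamma-2+}).
\end{equation}
The remainder after degree three satisfies this bound with $j=4$.

Consider the centered part of the contribution of degree $j$ to the sum in \eqref{e.loc}. Grouping the terms into cubes of side $r$ and using \eqref{e.ros} gains a factor $N^{-d/2}$ over \eqref{e.taylor}. Since $\frac d2+\gamma\ge2$, the result is $\O(N^{-1}\rho^{\gamma-2+})$ for $j=2,3$. For $j=1$ the centered part is $Y_r(\varphi Dh)$. Writing $\overline T_rP:=\E[T_0P]$, we obtain
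\begin{equation}\label{e.exp}
\int\varphi\,\Lb u=Y_r(\varphi Dh)+\sum_{j=1}^3\sum_{x\in\Zd}\varphi(x)\,\overline T_rP_{j,x}+\O(N^{-1}\rho^{\gamma-2+}).
\end{equation}

\smallskip
\emph{Step 3.} We estimate $\overline T_r$ by using \eqref{e.exp} on a larger scale. Let $P$ be a homogeneous $\Lb$--harmonic polynomial of degree $j\in\{1,2,3\}$, with coefficients at most $1$. Put
\[
\rho_1:=r^{7/6},\qquad h_1:=\rho_1^{1-j}P,\qquad u_1:=H_{B_{8\rho_1}}h_1.
\]
By Proposition~\ref{p.almost}, $\osc(u_1-h_1)=\O(\rho_1^{\gamma+})$. Apply \eqref{e.exp} to $u_1$, $h_1$ and $\varphi=k_{\rho_1}$, with any $r'\in[r,2r]$ as the smaller scale, and take expectations. By the mean value property and Poisson summation, $\sum_xk_{\rho_1}(x)D^ih_1(x)$ equals $D^ih_1(0)$ up to any power of $1/r$, and $D^ih_1(0)=0$ for $i\ne j$. Thus
\begin{equation}\label{e.mean}
\Big|\rho_1^{1-j}\,\overline T_{r'}P-\E\int k_{\rho_1}\Lb u_1\Big|\le Cr^{-1/6}\rho_1^{\gamma-2+}.
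\end{equation}
Since $\int k_{\rho_1}\Lb u_1=\int(u_1-h_1)\Lb k_{\rho_1}=\O(\rho_1^{\gamma-2+})$, we get $|\overline T_rP|\le C\rho_1^{\gamma+j-3+}$.

Now let $r$ be adapted to $\rho$, so that $\rho_1\simeq N\rho$. The terms $j=1,2$ of \eqref{e.exp} are then at most $CN^{\gamma+j-3}\rho^{\gamma-2+}\le CN^{-1/2}\rho^{\gamma-2+}$. If $d=3$, the term $j=3$ satisfies the last bound too, by \eqref{e.taylor}.

If $d\ge4$ and $j=3$, we use that the expectation in \eqref{e.mean} does not depend on $r'$. This gives $|\overline T_{r'}P-\overline T_rP|\le Cr^{-1/6+}$ for $r'\in[r,2r]$. Summing over dyadic scales, $|\overline T_rP|\le C$, and so the term $j=3$ is at most $C\|D^3h\|_{L^\infty(B_\rho(z))}$. As $N^{-1/2}\simeq\rho^{-1/26}$, the proof is complete.
\end{proof}

We next show that $\widehat\beta_r$ behaves like a white noise whose covariance does not depend on $r$.

\begin{proposition}\label{p.noise}
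Let $F,F'$ be vector-valued test functions at scale $\rho$, and let $r,r'$ be adapted to $\rho$. If $d\ge5$, then $Y_r(F)=\O(\rho^{-2-\kappa})$. If $d\in\{3,4\}$, there is a symmetric matrix $Q\ge0$, depending only on $\P$, such that
\[
Y_r(F)=\O(\rho^{-d/2})\qquad\text{and}\qquad\Big|\E\big[Y_r(F)Y_{r'}(F')\big]-\int F\cdot QF'\Big|\le C\rho^{-d-\kappa}.
\]
\end{proposition}

\begin{proof}
By \eqref{e.Tbound}, $\widehat\beta_r(x)=\O(r^{\gamma-2+})$. Hence $Y_r(F)=\O(N^{-d/2}r^{\gamma-2+})$ by \eqref{e.ros}, which settles the case $d\ge5$. Let $d\le4$, so that $\gamma-2=-d/2$ and $Y_r(F)=\O(\rho^{-d/2+})$.

\smallskip
\emph{Step 1.} The covariance. Define the nonnegative symmetric matrix
\[
Q_r:=\sum_{x\in\Zd}\cov\big(\widehat\beta_r(0),\widehat\beta_r(x)\big).
\]
Only $|x|\le11r$ contributes, and the sum of the absolute values is at most $Cr^{0+}$. Let $\square$ be a cube of side $l\in[r,C\rho]$. Freezing $F'$ over distances $11r$, and discarding the points within that distance of $\partial\square$, we find
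\begin{equation}\label{e.cov}
\Big|\E\big[Y_r(\one_\square F)Y_r(\one_\square F')\big]-\sum_{x\in\Zd\cap\square}F(x)\cdot Q_rF'(x)\Big|\le C\rho^{-2d}l^{d-1}r^{1+}.
\end{equation}
Apply \eqref{e.loc} with $h$ linear and $u=H_{B_{8\rho}(z)}h$, once with $r$ and once with $r'$. The left side is the same in both cases. Subtracting and centering, we get
\begin{equation}\label{e.consist}
Y_r(F)-Y_{r'}(F)=\O(N^{-1}\rho^{-d/2+}).
\end{equation}
Take $\rho=r^{13/12}$ and $r'\in[r,2r]$, and let $F$ be $k_\rho$ times a constant vector. Then \eqref{e.consist} and \eqref{e.cov}, with $l\simeq\rho$, give $|Q_r-Q_{r'}|\le Cr^{-1/12+}$. Therefore $Q_r$ has a limit $Q$, and
\begin{equation}\label{e.Q}
|Q_r-Q|\le Cr^{-1/13}.
\end{equation}
The covariance estimate follows from \eqref{e.cov}, \eqref{e.consist} and \eqref{e.Q}.

\smallskip
\emph{Step 2.} Higher moments. Split $Y_r(F)$ over cubes of side $l:=(r\rho)^{1/2}$. By \eqref{e.cov} and \eqref{e.Q}, each piece has variance at most $Cl^d\rho^{-2d}$. By \eqref{e.ros}, each piece is $\O(l^{d/2}\rho^{-d}r^{0+})$. The first inequality of \eqref{e.ros} now gives, for $p\ge4$,
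\[
\|Y_r(F)\|_p\le C\rho^{-d/2}\big(1+(\rho/l)^{d/p-d/2}r^{0+}\big)\le C\rho^{-d/2}.\qedhere
\]
\end{proof}

\section{Optimal scaling and Gaussian limits}\label{s.opt}

\begin{proof}[Proof of Theorems~\ref{t.rate} and~\ref{t.clt}]
We use the notation of Section~\ref{s.almost} with $h:=R\,\ub(\cdot/R)$, so that $w=R(u^\ep-\ub)(\cdot/R)$. By linearity and the Schauder estimates we may assume that $\Lip h\le1$ and $|D^3h|\le R^{-2}$. Put
\[
\mu:=R\,\err(1/R),
\]
which equals $R^{1/2}$, $(\log R)^{1/2}$ or $1$, according to the dimension. For Theorem~\ref{t.rate} we must show that $w(x_0)=\O(\mu)$ for $x_0\in V$. By Proposition~\ref{p.almost}, $w=\O(1)$ at points within a bounded distance of $\partial V$. We may therefore assume that $\dd(x_0)$ exceeds a large constant.

\smallskip
\emph{Step 1.} We decompose the Green function $G$ of $-\Lb$ in $V$ with pole $x_0$. Let $\mathcal P\ni x_0$ be a set of a fixed finite number of points of $V$, whose distances from each other and from $\partial V$ exceed a large constant. For Theorem~\ref{t.rate} we take $\mathcal P=\{x_0\}$. Put $\dd_*:=\dist(\cdot,\mathcal P\cup\partial V)$.

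Take a Whitney partition of unity $\{\chi_i\}$ of $V\setminus\mathcal P$, with $\chi_i$ supported in $B_{\rho_i}(z_i)$, where $\rho_i=\dd_*(z_i)/20$ and the balls $B_{10\rho_i}(z_i)$ have bounded overlap. Keep only those $i$ for which $\rho_i$ exceeds the constant required in Section~\ref{s.cg}, and let $\chi$ be the sum of these $\chi_i$. By Harnack's inequality and interior estimates,
\[
\chi_iG=m_i\varphi_i,\qquad m_i:=\rho_i^dG(z_i),
\]
where $\varphi_i$ is a test function at scale $\rho_i$. For every $t>0$,
\begin{equation}\label{e.layers}
\int_{\{t\le\dd_*\le2t\}}G\le Ct^2,\qquad\text{and hence}\qquad\sum_{i\,:\,t\le\rho_i\le2t}m_i\le Ct^2.
\end{equation}
Near $\mathcal P$ this follows from $G\le C|\cdot-x_0|^{2-d}$. For the layer $\{t\le\dd\le2t\}$, note that its Green potential is at most $Ct^{3/2}\dd^{1/2}$ by \eqref{e.barrier}, and attains its maximum in the layer.

\smallskip
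\emph{Step 2.} We represent $w(x_0)$. The function $\Lb(\chi G)$ is supported in $\{1\le\dd_*\le C\}$, where it is bounded by $CG$. By \eqref{e.layers}, its $L^1$ norm is at most $C$. Its integral over the part of its support near $x_0$ is $-1$, and over the part near any other point of $\mathcal P$ it is $0$. By Proposition~\ref{p.almost}, $w=\O(1)$ near $\partial V$, and $w$ has oscillation $\O(1)$ near each point of $\mathcal P$. Therefore
\[
-w(x_0)=\int w\,\Lb(\chi G)+\O(1)=\sum_im_i\int\varphi_i\,\Lb u+\O(1).
\]
By Proposition~\ref{p.almost} again, Proposition~\ref{p.cg} applies in each ball $B_{8\rho_i}(z_i)$. Put $r_i:=\rho_i^{12/13}$ and $Y_i:=Y_{r_i}(\varphi_iDh)$. Then
\begin{equation}\label{e.rep}
-w(x_0)=\sum_im_iY_i+\O\Big(1+\sum_im_i\big(R^{-2}+\rho_i^{\gamma-2-\kappa}\big)\Big).
\end{equation}
By \eqref{e.layers}, the remainder is $\O(R^{1/2-\kappa})$ if $d=3$ and $\O(1)$ if $d\ge4$.

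\smallskip
\emph{Step 3.} We prove Theorem~\ref{t.rate}. If $d\ge5$, then $Y_i=\O(\rho_i^{-2-\kappa})$, and $\sum m_iY_i=\O(1)$ by \eqref{e.layers}. Let $d\le4$ and put $\sigma_i:=m_i\rho_i^{-d/2}$. By Proposition~\ref{p.noise}, $m_iY_i=\O(\sigma_i)$. Each $Y_i$ is centered and depends only on the coefficients in $B_{2\rho_i}(z_i)$, so \eqref{e.ros} applies. Since
\[
\sum_i\sigma_i^2\le C\int_{1\le|y|\le CR}|y|^{4-2d}\,dy\le C\mu^2,
\]
we obtain $w(x_0)=\O(\mu)$.

\smallskip
\emph{Step 4.} We prove Theorem~\ref{t.clt}. Let $\mathcal P$ be the dilation by $R$ of a fixed finite subset of $U$, and write $x_0=Rx$. The remainder in \eqref{e.rep} is $o(\mu)$ in $L^2(\P)$. Moreover
\begin{equation}\label{e.small}
\sum_i\sigma_i^2\rho_i^{-\kappa}\le C\int_{\{\dd_*\ge1\}}G^2\dd_*^{-\kappa}=o(\mu^2).
\end{equation}
Each $Y_i$ is correlated with a bounded number of $Y_j$, all with $\rho_j\simeq\rho_i$. By Proposition~\ref{p.noise} and \eqref{e.small},
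\[
\E\Big[\Big(\sum_im_iY_i\Big)^2\Big]=\int\chi^2G^2\,Dh\cdot QDh+o(\mu^2).
\]
After division by $\mu^2$, this converges to the variance in the statement. For $d=3$ this follows by scaling. For $d=4$ it follows from $\int_{B_R\setminus B_1}\Gamma_{\overline q}^2=(8\pi^2)^{-1}(\det\Ab)^{-1/2}\log R$.

Now split each $m_iY_i$ over cubes of side $r_i$. With $N_i:=\rho_i/r_i$, this gives at most $CN_i^d$ centered pieces, each of which is $\O(\sigma_iN_i^{-d/2}\rho_i^{0+})$. The family of all pieces has a dependency graph of bounded degree. The sum of their third absolute moments is at most $C\sum\sigma_i^3\rho_i^{-\kappa}$, which is $o(\mu^3)$ by \eqref{e.small}. Lyapunov's central limit theorem holds for dependency graphs of bounded degree \cite{CS}, so $w(x_0)/\mu$ has the stated Gaussian limit.

The partition $\{\chi_i\}$ is the same for all poles in $\mathcal P$. The argument therefore applies to every linear combination of the values of $w$ on $\mathcal P$, which gives the joint convergence in (i).
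\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.corr}]
Let $\phi_R$ be the average of $H_{B_R(z)}(e\cdot x)-e\cdot x$ over $z\in\Zd\cap B_{R/2}$. It solves the corrector equation in $B_{R/2}$, and each term of the average is $\O(1)$ at every point, by Theorem~\ref{t.rate}. A fixed lattice translation changes only a fraction $C/R$ of the terms, so $\phi_R$ is stationary up to an error $\O(1/R)$. Any weak limit in $L^2_{\mathrm{loc}}(\Rd;L^2(\P))$ is thus stationary. By Mazur's lemma and interior estimates, it is almost surely a locally uniform limit of convex combinations of the $\phi_R$. Hence it solves the equation, and it has all moments by Fatou's lemma.
\end{proof}

\section{Homogenization for weak drifts}\label{s.weak}

We use two facts about the initial scale. First, let $b$ and $b'$ be two drifts with the same matrix $A$, and let $B$ be a ball of radius $R$. By Girsanov's theorem, the relative entropy of the two diffusions stopped on $\partial B$ is at most $C(R)\sup|b-b'|^2$. Pinsker's inequality gives
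\begin{equation}\label{e.girs}
|H_Bg-H'_Bg|\le C(R)\sup|b-b'|\,\sup|g|.
\end{equation}

Second, suppose that $b=0$. The theorem of \cite{AS}, in the form of \cite[Proposition~2.3]{AL}, provides a matrix $a_0$ with $\lambda\,\Id\le a_0\le\Lambda\,\Id$ and the following property. For each $\sigma\in(0,1]$ and $p<\infty$, the supremum of $\|u^\ep-\ub\|_{L^\infty(B_1)}$ over $\|g\|_{C^{0,\sigma}(\partial B_1)}\le1$ has $L^p(\P)$ norm at most $C\ep^c$. Here $\ub$ is defined with $a_0$, and $C,c$ depend only on $(\sigma,p,d,\lambda,\Lambda)$. Together with the Krylov--Safonov estimate, this gives
\begin{equation}\label{e.AS}
\|\eta(R;(a_0,0))\|_p\le CR^{-c}\qquad\text{if }b=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.weak}]
Fix $\alpha=\frac14$ and $p=8d$, and fix $N$ large enough for Lemma~\ref{l.flow} and for \eqref{e.pirec} with $M=N$. Let $e\le e_*$ be small in terms of $N$. By \eqref{e.AS} and \eqref{e.girs}, we can choose $R_0$ and then $\delta_0\le1/(3R_0)$ so that, for every drift bounded by $3\delta_0$,
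\[
\|\eta(R_0;(a_0,0))\|_p\le e\qquad\text{and}\qquad\pi(R_0)=0.
\]
We run the flow of Lemma~\ref{l.flow}. By \eqref{e.pirec}, \eqref{e.flow} and induction,
\begin{equation}\label{e.piflow}
\pi(R_n)\le C(N)\,eN^{-\alpha n}
\end{equation}
up to and including the stopping index.

\smallskip
\emph{Step 1.} If the flow never stops, then (H) holds. Let $a$ be as in \eqref{e.flowlim}. By the maximum principle it suffices to consider smooth $g$. Given a large $M_1$, write $1/\ep=MR_n$ with $M\in[M_1,NM_1]$. By \eqref{e.flowlim} and \eqref{e.piflow}, the hypotheses of Lemma~\ref{l.comp}(i), with $q=(a,0)$ and $r=R_n$, hold with probability tending to one. Applying the lemma to the rescalings of $\pm\ub$, we find $|u^\ep-\ub|\le C(g)/M_1$ on that event.

\smallskip
\emph{Step 2.} If $\P$ is symmetric, then $a_0$ is invariant under the group and $\mathcal R_r$ commutes with its action. So each $\beta_n$ is a common fixed vector, and hence zero. The flow never stops, which proves (ii).

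\smallskip
\emph{Step 3.} We prove (i) by a shooting argument. For $s\in\overline B_{2\delta_0}$, consider the flow for the drift $b+s$. Suppose, for a contradiction, that for every $s$ it stops at some index $n(s)$. Let $\nu(s)$ be the unit vector in the direction of $y_{n(s)}(s)$.

By \eqref{e.girs}, each step of the flow is continuous in $s$. Hence $n(s')\le n(s)$ for $s'$ near $s$. If $n(s')=j<n(s)$ for $s'$ arbitrarily close to $s$, then $|y_j(s)|=1/N$. In that case \eqref{e.flow} shows that $n(s)=j+1$, and that the directions of $y_j(s)$ and $y_{j+1}(s)$ differ by at most $CNe$. In all cases $|\nu(s')-\nu(s)|\le\frac1{10}$ for $s'$ near $s$.

A partition of unity now yields a continuous map $\widetilde\nu$ with $|\widetilde\nu-\nu|\le\frac1{10}$. By Brouwer's theorem, $s\mapsto-2\delta_0\widetilde\nu(s)/|\widetilde\nu(s)|$ has a fixed point $s$. The unit vector $\nu_0:=-s/(2\delta_0)$ satisfies $\nu_0\cdot\nu(s)\ge\frac12$ and $(b+s)\cdot\nu_0<0$. Thus $\nu_0\cdot x$ is a supersolution in every environment.

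Let $n=n(s)$, and rescale so that $R_n=1$. Then $|\beta_n|\le2$ and $\beta_n\cdot\nu_0\ge1/(2N)$. For $M\ge C$, the function
\[
h(x):=\frac{|x|^2}{20NM}-\nu_0\cdot x
\]
is $2$-Lipschitz in $B_M$ and satisfies $L_{q_n}h\le0$ there. Take $M=C_1N$ with $C_1$ a large constant. If $e$ is small, then by \eqref{e.flow} and \eqref{e.piflow} the hypotheses of Lemma~\ref{l.comp}(i) hold with positive probability. On that event
\[
\frac{C_1}{20}\le\frac M{20N}-H_{B_M}(\nu_0\cdot x)(0)=H_{B_M}h(0)\le C,
\]
which is false for $C_1$ large. So the flow never stops for some $s$, and we take $\overline b=-s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
The law is invariant under all signed permutations of the coordinates. By Theorem~\ref{t.weak}(ii), (H) holds for small $\delta$, and $\Ab=\Id$ by symmetry.

\smallskip
\emph{Step 1.} Let $d\le4$. We track the dependence of \eqref{e.Q} on $\delta$. For any $\alpha,p$ as in Lemma~\ref{l.flow}, start the flow from $R_0=N$ and $q_0=(\Id,0)$. By \eqref{e.girs} we may take $e=C\delta$. By symmetry the flow never stops and each $a_n$ is a multiple of $\Id$. Hence
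\[
\|\eta(r;\overline q)\|_p\le C\delta r^{-\alpha}\qquad\text{for }r\geq1\text{ and }\delta\le\delta(\alpha,p),
\]
with $C$ independent of $\delta$. Since $\pi(r)=0$ for $r\le c/\delta$, \eqref{e.pirec} gives $\pi(r)\le C_Kr^{-K}$ uniformly for $\delta\le\delta(K)$.

The proof of \eqref{e.Q} uses only finitely many of the bounds \eqref{e.eta}, so its constants are uniform for small $\delta$. Moreover, the bound on $\widehat\beta_r$ and the bounds on the two error terms in \eqref{e.loc} each contain a factor $\eta$. So \eqref{e.consist} and the bound on $Y_r(F)$ gain a factor $\delta$, and \eqref{e.cov} gains a factor $\delta^2$. Thus
\[
|Q-Q_r|\le C\delta^2r^{-1/13}.
\]

\smallskip
\emph{Step 2.} Fix $r$ and a unit vector $\nu$, and let $v:=H_{B_{5r}(x)}(\nu\cdot y)$. Then
\[
\nu\cdot\widehat\beta_r(x)=(k_r*\Delta v)(x)=-\delta\big(k_r*(b_0\cdot Dv)\big)(x).
\]
As $\delta\to0$, we have $Dv\to\nu$ in $B_r(x)$, uniformly over all environments. Therefore
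\[
\lim_{\delta\to0}\delta^{-2}Q_r=\sum_{x\in\Zd}\cov\big(k_r*b_0(0),\,k_r*b_0(x)\big)=\Big(\sum_{z\in\Zd}k_r*\zeta(z)\Big)^2\Id.
\]
The right side tends to $\Id$ as $r\to\infty$. Together with Step 1, this proves (i).

\smallskip
\emph{Step 3.} For (ii), note that $w=\ep^{-1}(u^\ep-\ub)(\ep\,\cdot)$ solves $Lw=-b\cdot e_1$ in $B_1$, and that $b\cdot e_1$ does not vanish identically there. By interior estimates, the infimum of $\|w\|_{L^1(B_1)}$ over all solutions of this equation is positive, and it does not depend on $\ep$. Hence $\E\|w\|_{L^1(B_1)}\ge c$, which gives (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFL} S. Armstrong, B. Fehrman and J. Lin, Green function and invariant measure estimates for nondivergence form elliptic homogenization, arXiv:2211.13279.

\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat, The additive structure of elliptic homogenization, \emph{Invent. Math.} 208 (2017).

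\bibitem{AL} S. Armstrong and J. Lin, Optimal quantitative estimates in stochastic homogenization for elliptic equations in nondivergence form, \emph{Arch. Ration. Mech. Anal.} 225 (2017).

\bibitem{AS} S. Armstrong and C. Smart, Quantitative stochastic homogenization of elliptic equations in nondivergence form, \emph{Arch. Ration. Mech. Anal.} 214 (2014).

\bibitem{AvL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization II: equations in non-divergence form, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{BB} E. Baur and E. Bolthausen, Exit laws from large balls of (an)isotropic random walks in random environment, \emph{Ann. Probab.} 43 (2015).

\bibitem{BCDG} N. Berger, M. Cohen, J.-D. Deuschel and X. Guo, An elliptic Harnack inequality for difference equations with random balanced coefficients, \emph{Ann. Probab.} 50 (2022).

\bibitem{BSZ} E. Bolthausen, A.-S. Sznitman and O. Zeitouni, Cut points and diffusive random walks in random environment, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).

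\bibitem{BZ} E. Bolthausen and O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments, \emph{Probab. Theory Related Fields} 138 (2007).

\bibitem{BK} J. Bricmont and A. Kupiainen, Random walks in asymmetric random environments, \emph{Comm. Math. Phys.} 142 (1991).

\bibitem{CS} L. H. Y. Chen and Q.-M. Shao, Normal approximation under local dependence, \emph{Ann. Probab.} 32 (2004).

\bibitem{F} B. Fehrman, Exit laws of isotropic diffusions in random environment from large domains, \emph{Electron. J. Probab.} 22 (2017).

\bibitem{GO} A. Gloria and F. Otto, The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations, arXiv:1510.08290.

\bibitem{GST} X. Guo, T. Sprekeler and H. V. Tran, Homogenization of non-divergence form operators in i.i.d.\ random environments, arXiv:2512.04410.

\bibitem{GT} X. Guo and H. V. Tran, Optimal convergence rates in stochastic homogenization in a balanced random environment, arXiv:2301.01267.

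\bibitem{PV} G. Papanicolaou and S. R. S. Varadhan, Diffusions with random coefficients, in \emph{Statistics and Probability: Essays in Honor of C. R. Rao}, North-Holland, 1982.

\bibitem{SZ} A.-S. Sznitman and O. Zeitouni, An invariance principle for isotropic diffusions in random environment, \emph{Invent. Math.} 164 (2006).

\end{thebibliography}

\end{document}
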